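\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,a4wide}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conv}{Conv}
\newcommand{\F}{\mathscr F}
\newcommand{\B}{\mathscr B}
\newcommand{\M}{\mathscr M}
\newcommand{\K}{\mathscr K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\bd}{\partial_\infty}

\begin{document}

\title[Characters and Chabauty limits for lattices of buildings]{Boundary maps, characters and Chabauty limits for lattices of affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
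Let $\Gamma$ be a uniform lattice of a thick, locally finite, irreducible affine building of dimension at least two, possibly exotic. We prove that every extreme character of $\Gamma$ is either finite-dimensional or supported on the identity. Moreover, every subgroup of infinite index has conjugates converging to the trivial group in the Chabauty topology, and every ergodic measure-preserving action on a non-atomic probability space is essentially free. These results follow from a description of the equivariant maps from the chambers at infinity to the state space of a $C^*$-algebra. They were known for arithmetic lattices. For exotic lattices they contain the normal subgroup theorems of Bader--Furman--L\'ecureux and L\'ecureux--Witzel, of which we obtain a new proof.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The boundary of a building is closely tied to the subgroups of the groups that act on it. Extending work of Guivarc'h and R\'emy \cite{GR}, Caprace and L\'ecureux \cite{CL} showed that the combinatorial compactification of a locally finite building accounts for its amenable automorphism groups. They also showed that, for a strongly transitive group, this compactification can be recovered from the limits of stabilisers in the \textbf{Chabauty topology}. L\'ecureux \cite{Lec} then proved that the boundary action is amenable. For lattices in semisimple groups of higher rank, amenability of the boundary action is the starting point of a rigidity theory which leads from Margulis' normal subgroup theorem \cite{Mar} to the classification of invariant random subgroups and of characters.

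That theory makes constant use of the ambient semisimple group. In dimension two, however, there are many \textbf{exotic} affine buildings, which are not Bruhat--Tits buildings, and many of them admit a \textbf{uniform lattice}, that is, a group of automorphisms acting properly and cocompactly (see for instance \cite{CMSZ}). No group acts strongly transitively on an exotic building \cite[Corollary~E]{CM}. Our aim is to establish the rigidity of characters and of the Chabauty space for all these lattices, using only the geometry of apartments and sectors.

\medskip
A \textbf{character} of a group is a conjugation-invariant positive definite function with value $1$ at the identity. It is \textbf{extreme} if it is an extreme point of the convex set of characters. The indicator function $\one_e$ of the identity is a character, namely that of the regular representation.

\begin{thmintro}\label{thm:char}
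Let $X$ be a thick, locally finite, irreducible affine building of dimension at least $2$, and let $\Gamma<\Aut(X)$ be a uniform lattice.
\begin{enumerate}[(i)]
\item Every extreme character of $\Gamma$ is either $\one_e$ or the normalised trace of a finite-dimensional irreducible unitary representation.
\item Every non-zero unitary representation of $\Gamma$ either has a non-zero finite-dimensional subrepresentation or weakly contains the regular representation.
\end{enumerate}
\end{thmintro}

The second theorem describes the dynamics of $\Gamma$ on its Chabauty space, and with it the stabilisers in arbitrary actions.

\begin{thmintro}\label{thm:chab}
Let $X$ and $\Gamma$ be as in Theorem~\ref{thm:char}.
\begin{enumerate}[(i)]
\item Every subgroup of infinite index in $\Gamma$ has a sequence of conjugates which converges to the trivial subgroup in the Chabauty topology.
\item Every minimal action of $\Gamma$ on an infinite compact Hausdorff space is topologically free.
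\item Every ergodic measure-preserving action of $\Gamma$ on a non-atomic standard probability space is essentially free.
\end{enumerate}
\end{thmintro}

For lattices in semisimple groups, statement (iii) is the theorem of Stuck and Zimmer \cite{SZ}, extended to local fields by Levit \cite{Lev}. The other statements of Theorems~\ref{thm:char} and~\ref{thm:chab} are due in that setting to Bekka \cite{Bek07}, Peterson \cite{Pet}, Boutonnet--Houdayer \cite{BH} and Bader--Boutonnet--Houdayer \cite{BBH}; see also \cite{FG} for Theorem~\ref{thm:chab}(i). For exotic lattices, the strongest earlier result in this direction that we know of is the normal subgroup theorem, which is the special case of Theorem~\ref{thm:chab}(i) where the subgroup is normal. It was proved by Bader, Furman and L\'ecureux \cite{BFL} in type $\tilde A_2$, and by L\'ecureux and Witzel \cite{LW} for all two-dimensional buildings. We do not use it. The reduced $C^*$-algebras of exotic lattices are studied in \cite{LLV}.

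By \cite{TW,LW}, some buildings of type $\tilde C_2$ have simple uniform lattices. Such a group is infinite, simple and finitely generated, so it has no non-trivial finite-dimensional representation. We thus obtain Kazhdan CAT(0) groups with exactly two extreme characters, in which every proper subgroup has conjugates tending to the trivial group. The first finitely presented Kazhdan groups with only two ergodic invariant random subgroups were found by Caprace and Thom \cite{CT} among Kac--Moody groups.

\medskip
Both theorems come from a result on the set $\Delta$ of chambers at infinity of $X$, endowed with its natural measure class. Let $A$ be a separable unital $C^*$-algebra on which $\Gamma$ acts. A \textbf{boundary map} is a measurable $\Gamma$-equivariant map $C\mapsto\beta_C$ from $\Delta$ to the state space of $A$, considered up to null sets. Boundary maps form a compact convex set. In the next statement the lattice need not be uniform.

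\begin{thmintro}\label{thm:boundary}
Let $X$ be as in Theorem~\ref{thm:char}, let $\Gamma$ be a type-preserving lattice of $X$, and let $\beta$ be an extreme boundary map. Then there are a set $J$ of types and a conull set $\Delta'\subset\Delta$ such that, for all $C,C'\in\Delta'$,
$$
\|\beta_C-\beta_{C'}\|=
\begin{cases}
0&\text{if $C$ and $C'$ have the same face of type $J$,}\\
2&\text{otherwise.}
\end{cases}
$$
\end{thmintro}

For maps with values in Dirac measures, this is the analogue of Margulis' factor theorem. In general it plays the role of the Nevo--Zimmer theorem \cite{NZ} and of its non-commutative versions \cite{BH,BBH}. Those theorems produce an equivariant copy of the algebra of functions on a flag variety, and we do not prove this stronger conclusion. The idea that singularity of boundary maps is enough to control characters is due to Bader, Boutonnet, Houdayer and Peterson \cite{BBHP}. It matters that Theorem~\ref{thm:boundary} holds for \emph{all} pairs in $\Delta'$, since it will be applied to the pairs $(C,\gamma C)$, which form a null set.

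\medskip
The main tool is the space of parametrised apartments of $X$, on which the affine Weyl group acts preserving a measure. We first show that the states attached to two generic \emph{adjacent} chambers are equal or at distance $2$. We then choose elements of $A$ which separate such states, and average them along a translation parallel to a wall. The averages depend only on a distant part of a half-strip. This part can be shared by an apartment through $C$ and an apartment through $C'$, so that the ordinary ergodic theorem separates $\beta_C$ from $\beta_{C'}$. Singular translations have been used in this subject since \cite{Mar} and \cite{NZ}. Their ergodic theory on exotic buildings, together with the measures we use, goes back to Bader, Caprace and L\'ecureux \cite{BCL}; see also \cite{BFL,LW}. We prove what we need of it directly.

\medskip
Section~\ref{sec:apartments} introduces the space of apartments and relates it to sectors. Section~\ref{sec:ergodic} proves that translations act ergodically, and deduces that almost every vertex at infinity has a trivial stabiliser. Theorem~\ref{thm:boundary} is proved in Section~\ref{sec:boundary}, and Theorems~\ref{thm:char} and~\ref{thm:chab} in Section~\ref{sec:char}.

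\section{The space of apartments}\label{sec:apartments}

\subsection{Preliminaries}

From now on $X$ is a thick, locally finite building of irreducible affine type $(W,S)$ and dimension $n\geq2$, with its complete system of apartments. Our reference for buildings is \cite{AB}. The chambers of $X$ are called \textbf{alcoves}. The word \textbf{chamber} is kept for the spherical building at infinity $\bd X$, which is thick and has chamber set $\Delta$. In both buildings, $\delta$ denotes the Weyl distance.

We realise the Coxeter complex $\Sigma$ in a Euclidean space $V$, so that its walls are the hyperplanes $\{\alpha=k\}$, where $k\in\Z$ and $\alpha$ belongs to a reduced irreducible root system. Thus $W=\Lambda\rtimes W_0$, where $\Lambda$ is the coroot lattice. Fix simple roots $\alpha_1,\dots,\alpha_n$, with reflections $s_1,\dots,s_n\in W_0$, and a base alcove $x_0$ of $\Sigma$. Let $\omega_0$ be the chamber of $\bd\Sigma$ on which the simple roots are positive, and put $\omega_i=s_i\omega_0$. The vertex of $\omega_0$ which is not in $\omega_i$ has \textbf{type} $i$.

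Subsets of $\Sigma$ are non-empty sets of alcoves. Such a set is \textbf{convex} if it contains all minimal galleries between its elements; equivalently, it is an intersection of half-apartments. We write $\M(Y)$ for the set of walls which separate two alcoves of $Y$. Then $\M(\Conv(Y))=\M(Y)$, and $\M(Y\cup Z)=\M(Y)\cup\M(Z)$ whenever $Y$ meets $Z$.

An \textbf{embedding} of $Y\subset\Sigma$ is a map from $Y$ to the alcoves of $X$ which preserves $\delta$. It extends uniquely to an embedding of $\Conv(Y)$, and it extends to $\Sigma$ \cite[Theorem~5.73]{AB}. Let $\F$ be the locally compact space of embeddings of $\Sigma$. Type-preserving automorphisms of $X$ act on $\F$ on the left, and $W$ acts on the right. Each $f\in\F$ induces an isometry of $V$ onto an apartment of $X$, and an isomorphism of $\bd\Sigma$ onto an apartment of $\bd X$. All apartments of $\bd X$ arise in this way.

Two apartments contain a common sector for each chamber at infinity that they share, and there is an isomorphism between them which fixes their intersection \cite[Chapter~11]{AB}. As an element of $W$ fixing a chamber of $\bd\Sigma$ is a translation, we get the following.
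\begin{equation}\label{eq:agree}
\parbox{0.86\linewidth}{\emph{If $f(\omega)=f'(\omega)$ for all $\omega$ in a non-empty set $\Omega$ of chambers of $\bd\Sigma$, then there is $\lambda\in\Lambda$ such that, for each $\omega\in\Omega$, the maps $f$ and $f'\lambda$ agree on a sector pointing to $\omega$.}}
\end{equation}

Since $X$ is thick and its residues of rank two are spherical, panels of the same or of conjugate types contain equally many alcoves \cite[\S2]{Par}. So each wall $H$ of $\Sigma$ has a weight $q_H\geq2$ such that every $f\in\F$ maps the panels on $H$ to panels containing $q_H+1$ alcoves.

\subsection{Counting embeddings}

\begin{lemma}\label{lem:count}
Let $Y\subset Z$ be convex sets such that $\M(Z)\setminus\M(Y)$ is finite. Every embedding of $Y$ has exactly $\prod_{H\in\M(Z)\setminus\M(Y)}q_H$ extensions to $Z$.
\end{lemma}

\begin{proof}
If $Y\neq Z$, choose adjacent alcoves $y\in Y$ and $z\in Z\setminus Y$, and let $H$ be the wall between them. By convexity $Y$ lies on one side of $H$. Hence $\delta(y',z)=\delta(y',y)\delta(y,z)$ for all $y'\in Y$, and the lengths add up. An embedding $g$ of $Y$ therefore extends to $Y\cup\{z\}$ by sending $z$ to any of the $q_H$ alcoves at Weyl distance $\delta(y,z)$ from $g(y)$. Each such extension extends uniquely to $\Conv(Y\cup\{z\})$, whose set of walls is $\M(Y)\cup\{H\}$. We conclude by induction.
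\end{proof}

It follows that there is a Radon measure $m$ on $\F$ such that
$$m\{f\in\F : f|_Y=g\}=\prod_{H\in\M(Y)}q_H^{-1}$$
for every embedding $g$ of a finite convex set $Y$. It has full support and is invariant under both actions on $\F$.

For $Y$ convex, let $\B(Y)$ be the $\sigma$-algebra generated by $f\mapsto f|_Y$ and the null sets. Given an embedding $g$ of $Y$, Lemma~\ref{lem:count} provides a probability measure $m_g$ on $\{f: f|_Y=g\}$ which is uniform on the extensions of $g$ to $\Conv(Y\cup Z)$, for each finite $Z$. The $m_g$ are the conditional measures of $m$ given $\B(Y)$. This is clear if $Y$ is finite. The general case follows by martingale convergence, because by Lemma~\ref{lem:count} the law of $f|_Z$ under $m_g$ does not change when $g$ is restricted to a large enough finite convex subset of $Y$.

\begin{lemma}\label{lem:indep}
Let $Y_0\subset Y_1\cap Y_2$ be convex sets with $\M(Y_1)\cap\M(Y_2)=\M(Y_0)$, and let $g$ be an embedding of $Y_0$. Then $f|_{Y_1}$ and $f|_{Y_2}$ are independent under $m_g$. In particular, a function which is measurable for both $\B(Y_1)$ and $\B(Y_2)$ is $\B(Y_0)$-measurable.
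\end{lemma}

\begin{proof}
We may assume that each $Y_j$ is the convex hull of $Y_0$ and a finite set. An extension of $g$ to $\Conv(Y_1\cup Y_2)$ is determined by its restrictions to $Y_1$ and $Y_2$. By Lemma~\ref{lem:count}, the number of these extensions equals the number of pairs consisting of an extension to $Y_1$ and an extension to $Y_2$. So all such pairs occur, with the same probability.
\end{proof}

\subsection{Invariance under reflections}

The next lemma replaces the fact that two opposite root groups generate a group containing a reflection.

\begin{lemma}\label{lem:reflection}
Let $r\in W$ be the reflection in a wall $H$, and let $h^+,h^-$ be the half-apartments bounded by $H$. If a bounded function $F$ on $\F$ is measurable for both $\B(h^+)$ and $\B(h^-)$, then $F(fr)=F(f)$ almost everywhere.
\end{lemma}

\begin{proof}
Choose $x\in h^+$ with a panel on $H$, and a panel $P$ of $X$ of the same type. It suffices to work on the set of those $f$ with $f(x)\in P$. This set is $r$-invariant, belongs to both $\sigma$-algebras and has finite measure, which we normalise to $1$.

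Let $Y\ni x$ be a finite convex $r$-invariant set, and put $Y^+=Y\cap h^+$. We consider embeddings of $Y^+$ which send $x$ into $P$. Call two of them, $g$ and $g'$, \emph{compatible} if $g$ and $g'r$ together form an embedding of $Y$. This relation is symmetric, and $(f|_{Y^+},fr|_{Y^+})$ is uniformly distributed over the compatible pairs.

Suppose that $g_2$ and $g_3$ are compatible with $g_1$. We claim that they are compatible with each other if and only if $g_2(x)\neq g_3(x)$. The condition is clearly necessary. Assume that it holds, and let $z\in Y^+$ have a panel on $H$. Then $g_1(z)$, $g_2(z)$ and $g_3(z)$ lie on a common panel, of type $\delta(z,rz)$. If we had $g_2(z)=g_3(z)$, the embeddings $g_1\cup g_2r$ and $g_1\cup g_3r$ would agree at $x$ and at $rz$. They would then agree at $rx$, which lies on a minimal gallery from $x$ to $rz$, contrary to the assumption. Hence $g_2\cup g_3r$ maps each minimal gallery in $Y$ to a gallery of the same reduced type, and is an embedding. This proves the claim.

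By Lemma~\ref{lem:count}, the condition $g_3(x)\neq g_2(x)$ is met by a proportion $1-q_H^{-1}>0$ of the embeddings $g_3$ compatible with $g_1$, whose number does not depend on $g_1$. So if $(g_1,g_2,g_3)$ is a uniformly distributed triple of pairwise compatible embeddings, each pair $(g_j,g_k)$ with $j\neq k$ is a uniformly distributed compatible pair.

Given $\varepsilon>0$, we can choose $Y$ and functions $\phi,\phi'$ such that $\phi(f|_{Y^+})$ and $\phi'(fr|_{Y^+})$ are both within $\varepsilon$ of $F$ in $L^1$. Then $\phi(g_1)$ and $\phi(g_2)$ are both within $2\varepsilon$ of $\phi'(g_3)$, hence within $4\varepsilon$ of each other. It follows that $F(fr)$ is within $6\varepsilon$ of $F(f)$ in $L^1$.
\end{proof}

\subsection{Sectors and the measure class at infinity}

Let $x$ be an alcove of $\Sigma$ and let $\tau$ be a simplex of $\bd\Sigma$, possibly empty. The \textbf{sector} $Q(x,\tau)$ is the convex hull of the translates of $x$ by the elements of $\Lambda$ in the closed cone over $\tau$. It is a combinatorial sector in the sense of \cite[\S2]{CL}. Explicitly,
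\begin{align*}
Q(x,\tau)&=\{y : \lfloor\alpha(y)\rfloor\geq\lfloor\alpha(x)\rfloor\text{ for every root $\alpha$ which is non-negative on $\tau$}\},\\
\M(Q(x,\tau))&=\{\{\alpha=k\} : \alpha\text{ is positive on the interior of $\tau$, and } k>\alpha(x)\}.
\end{align*}
Since a geodesic ray in $X$ is determined by its origin and its endpoint, the restriction of $f$ to $Q(x,\tau)$ determines, and is determined by, the pair $(f(x),f(\tau))$. Note that $Q(x,\omega)$ and $Q(x,-\omega)$ have no wall in common, for any chamber $\omega$.

A Borel set $B\subset\Delta$ is \textbf{null} if $\{f: f(\omega_0)\in B\}$ is $m$-null. By $W$-invariance, any other chamber of $\bd\Sigma$ gives the same notion. For an alcove $c$ of $X$, put
$$\Delta(x,c)=\{f(\omega_0) : f(x)=c\},$$
and let $\nu_{x,c}$ be the law of $f(\omega_0)$ conditioned on $f(x)=c$.

\begin{lemma}\label{lem:null}
A Borel set $B\subset\Delta(x,c)$ is null if and only if $\nu_{x,c}(B)=0$.
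\end{lemma}

\begin{proof}
Only the `if' part needs a proof. Let $y\in Q(x,\omega_0)$, so that $x\in Q(y,-\omega_0)$, and let $c'$ be an alcove with $\delta(c,c')=\delta(x,y)$. By Lemma~\ref{lem:indep}, the law of $f(\omega_0)$ conditioned on $f(x)=c$ and $f(y)=c'$ is $\nu_{y,c'}$. Hence $\nu_{y,c'}(B)=0$. By \eqref{eq:agree}, whenever $f(\omega_0)\in B$ we have $f\lambda(y)=c'$ for some such pair $(y,c')$ and some $\lambda\in\Lambda$. There are only countably many triples $(y,c',\lambda)$.
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $C,C'\in\Delta$.
\begin{enumerate}[(i)]
\item Some set $\Delta(x,c)$ contains both $C$ and $C'$.
\item If $C$ and $C'$ have distinct vertices of type $i$, there are $f,f'\in\F$ with $f(\omega_0)=C$ and $f'(\omega_i)=C'$ such that $\alpha_i$ is unbounded above and below on the set of alcoves where $f$ and $f'$ agree.
\end{enumerate}
\end{lemma}

\begin{proof}
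Let $*$ be the Demazure product on $W_0$. It is associative, and $s_j*v$ (resp.\ $v*s_j$) is the longer of $v$ and $s_jv$ (resp.\ $vs_j$). Put $w=\delta(C,C')$. For each $v\in W_0$ there is a chamber $D$ with
$$\delta(C',D)=v\qquad\text{and}\qquad\delta(C,D)=w*v.$$
Indeed, follow from $C'$ a gallery whose type is a reduced word for $v$, avoiding at each step the projection of $C$ on the panel being crossed. This is possible by thickness.

\medskip\noindent
(i) Taking for $v$ the longest element $w_0$ gives a chamber $D$ opposite both $C$ and $C'$. Choose $f,f'$ which send $-\omega_0$ to $D$, and send $\omega_0$ to $C$ and $C'$ respectively. Then apply \eqref{eq:agree}.

\medskip\noindent
(ii) Take $v=s_iw_0=\delta(\omega_i,-\omega_0)$. We have $s_j*v=v$ for $j\neq i$, and $s_i*v=w_0$. By assumption $s_i$ occurs in the reduced words for $w$, so that $w*v=w_0$. Thus $D$ is opposite $C$, and we may choose $f$ with $f(\omega_0)=C$ and $f(-\omega_0)=D$. Put $D'=f(-\omega_i)$. This chamber is adjacent to $D$, and
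$$\delta(C',D')=v\,\delta(-\omega_0,-\omega_i)=w_0,$$
because the lengths add up. Choose $f'$ with $f'(\omega_i)=C'$ and $f'(-\omega_i)=D'$. Then $f'(-\omega_0)$ is the projection of $C'$ on the common panel of $D$ and $D'$, which is $D$. By \eqref{eq:agree}, after composing $f'$ with a translation, $f$ and $f'$ agree on sectors pointing to $-\omega_0$ and to $-\omega_i$. The root $\alpha_i$ is unbounded below on the first and unbounded above on the second.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $J\subset\{1,\dots,n\}$, and let $w$ be the longest element of $\langle s_j : j\notin J\rangle$. Let $b$ be a Borel map from $\Delta$ to a standard Borel space. If $b(f(\omega_0))$ is almost everywhere equal to a Borel function of $f(w\omega_0)$, then there is a conull subset of $\Delta$ on which $b(C)$ depends only on the face of type $J$ of $C$.
\end{lemma}

\begin{proof}
Let $\tau$ be the face of type $J$ of $\omega_0$. A root is positive on both $\omega_0$ and $w\omega_0$ exactly when it is positive on the interior of $\tau$. By Lemma~\ref{lem:indep}, the map $b(f(\omega_0))$ is therefore $\B(Q(x,\tau))$-measurable for every $x$. This means that $b(C)$ is a function of the face of type $J$ of $C$ on a $\nu_{x,c}$-conull subset of each $\Delta(x,c)$. The union of the countably many exceptional sets is null by Lemma~\ref{lem:null}. Its complement has the required property by Lemma~\ref{lem:pairs}(i).
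\end{proof}

\section{Ergodicity of translations}\label{sec:ergodic}

In this section and the next, $\Gamma$ is a \textbf{type-preserving lattice} of $X$. This means that $\Gamma$ is a group of type-preserving automorphisms with finite alcove stabilisers, such that $\sum_c|\Gamma_c|^{-1}$ is finite when $c$ runs over a set of representatives of the orbits of alcoves.

\subsection{The quotient of the space of apartments}

Put $\chi(f)=|\Gamma_c|^{-1}$ if $f(x_0)=c$ is one of these representatives, and $\chi(f)=0$ otherwise. Then $\sum_\gamma\chi(\gamma f)=1$ for all $f$. For a bounded $\Gamma$-invariant function $F$ on $\F$, set
$$\overline m(F)=\int F\chi\,dm\Big/\int\chi\,dm.$$
This defines a probability measure $\overline m$ on $\Gamma\backslash\F$. It is unchanged if $\chi$ is replaced by any non-negative function whose $\Gamma$-translates add up to $1$, so it is $W$-invariant.

\begin{proposition}\label{prop:ergodic}
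Every non-zero translation $t\in\Lambda$ acts ergodically on $(\Gamma\backslash\F,\overline m)$. In particular, $\Gamma$ acts ergodically on $\Delta$.
\end{proposition}

\begin{proof}
Let $F$ be a bounded function on $\F$ which is invariant under $\Gamma$ and $t$. Its conditional expectations $F_Y$ on $\B(Y)$, for $Y$ finite and convex, are $\Gamma$-invariant and approximate $F$ in $L^1(\overline m)$. The function $F_Y(ft^k)$ is $\B(t^kY)$-measurable and is as close to $F$ as $F_Y$ is. Consequently, $F$ is $\B(Z)$-measurable for every convex set $Z$ which contains some translate $t^kY$, $k\in\Z$, of each finite set $Y$.

This applies to both half-apartments bounded by any wall which is not parallel to $t$. By Lemma~\ref{lem:reflection}, the function $F$ is invariant under the reflections in these walls. We claim that these reflections generate $W$. Let $U$ be the span of the roots which do not vanish on $t$. If a root $\alpha$ vanishes on $t$ and is not orthogonal to $U$, there is a root $\alpha'$ such that neither $\alpha'$ nor $s_{\alpha'}\alpha$ vanishes on $t$, and then $\alpha\in U$. So every root lies in $U$ or in $U^\perp$, and by irreducibility none lies in $U^\perp$. Thus each wall parallel to $t$ is the image of a non-parallel wall under the reflection in a non-parallel wall, and the claim follows.

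Hence $F$ is $W$-invariant. Applying the first paragraph to a translation pointing to the interior of $\omega_0$, we see that $F$ is measurable for both $\B(Q(x_0,\omega_0))$ and $\B(Q(x_0,-\omega_0))$. By Lemma~\ref{lem:indep} we have $F(f)=\phi(f(x_0))$ for some function $\phi$ on the alcoves of $X$. By $W$-invariance, $\phi$ takes equal values on adjacent alcoves. So it is constant.
\end{proof}

\subsection{Stabilisers of vertices at infinity}

An automorphism of $X$ which fixes $\bd X$ pointwise is trivial. Indeed it stabilises every apartment. By thickness every half-apartment is the intersection of two apartments, so it stabilises every half-apartment, and hence every alcove.

\begin{proposition}\label{prop:free}
Let $\gamma\in\Gamma\setminus\{e\}$. For almost every $C\in\Delta$, the chambers $C$ and $\gamma C$ have no vertex in common.
\end{proposition}

\begin{proof}
Let $p$ be a vertex of $\omega_0$, let $t\in\Lambda$ be a non-zero translation pointing to $p$, and fix $o\in V$. For each integer $R\geq0$, consider the finite set
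$$S_R(f)=\{\eta\in\Gamma_{f(p)} : d(\eta f(o),f(o))\leq R\},$$
where $d$ is the CAT(0) metric. The displacement of an isometry fixing $f(p)$ does not increase along rays pointing to $f(p)$. Hence $S_R(f)\subset S_R(ft)$. The cardinality of $S_R(f)$ is a $\Gamma$-invariant function and $t$ preserves $\overline m$, so that $S_R(ft^k)=S_R(f)$ for all $k\in\Z$ and almost all $f$. For such $f$, every element of $\Gamma_{f(p)}$ has bounded displacement along a line joining $f(-p)$ to $f(p)$, and therefore fixes $f(-p)$. By symmetry, $\Gamma_{f(p)}=\Gamma_{f(-p)}$ almost everywhere. Lemma~\ref{lem:factor} with $J=\varnothing$ now shows that $\Gamma_{f(p)}$ is almost everywhere constant.

Suppose that $\gamma$ fixes $f(p)$ for a set of $f$ of positive measure. This set is then conull. It is also closed, so it is the whole of $\F$. Thus the fixed point set of $\gamma$ in $\bd X$, which is convex, contains all vertices of the type of $p$. By irreducibility the orbit $W_0p$ spans $V$ positively, so every point of $\bd\Sigma$ lies in a spherical simplex with vertices in this orbit. Hence $\gamma$ fixes $\bd X$ pointwise, a contradiction. As $\gamma$ preserves types, the proposition follows.
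\end{proof}

\section{Boundary maps}\label{sec:boundary}

\subsection{Existence}

Let $A$ be a separable unital $C^*$-algebra on which $\Gamma$ acts, and let $S(A)$ be its state space. Measurability of maps into $A^*$ refers to the weak-$*$ topology. Since $A$ is separable, the norm is a Borel function on $A^*$. Boundary maps form a weak-$*$ compact convex subset of the dual of $L^1(\Delta,A)$. We represent each of them by a Borel map which is equivariant everywhere, by giving it the value $0$ on an invariant null set.

The following expresses the amenability of the boundary action, proved in much greater generality in \cite{Lec}. We recall the short argument in the case at hand.

\begin{lemma}\label{lem:exist}
Every non-empty compact convex $\Gamma$-invariant set $\K\subset S(A)$ is the target of some boundary map.
\end{lemma}

\begin{proof}
As stabilisers are finite, there is an equivariant map $\kappa$ from the alcoves of $X$ to $\K$. Choose a F\o lner sequence $(\Lambda_N)$ in $\Lambda$ such that all simple roots are at least $N$ on $\Lambda_N$. Let $\kappa_N(f)$ be the mean of $\kappa(f(\lambda x_0))$ over $\lambda\in\Lambda_N$. By \eqref{eq:agree}, we have $\|\kappa_N(f)-\kappa_N(f')\|\to0$ whenever $f(\omega_0)=f'(\omega_0)$. Choose a Borel map $C\mapsto f_C$ with $f_C(\omega_0)=C$. Any weak-$*$ cluster point of the maps $C\mapsto\kappa_N(f_C)$ is then equivariant and takes its values in $\K$.
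\end{proof}

Fix a boundary map $\beta$ and a type $i$. The function $\|\beta_{f(\omega_0)}-\beta_{f(\omega_i)}\|$ on $\F$ is invariant under $\Gamma$ and $\Lambda$. By Proposition~\ref{prop:ergodic} it is almost everywhere equal to a constant, which we denote by $d_i$. We study first these constants, and then their influence on arbitrary pairs of chambers.

\subsection{Adjacent chambers}

\begin{proposition}\label{prop:adjacent}
If $\beta$ is extreme, then $d_i=0$ or $d_i=2$.
\end{proposition}

\begin{proof}
Let $\sigma=\omega_0\cap\omega_i$. For $C\in\Delta$, let $u(C)$ be the panel of $C$ which has the type of $\sigma$. For an embedding $g$ of a convex subset of $\Sigma$, put
$$\psi_g=\int\beta_{f(\omega_0)}\,dm_g(f).$$
Given a panel $u$ of the type of $\sigma$, there are countably many embeddings $g$ of sectors $Q(x,\sigma)$ such that $g(\sigma)=u$, since $g$ is determined by $x$ and $g(x)$. Let $z_u\in A^{**}$ be the supremum of the central supports of the corresponding functionals $\psi_g$. The space $N_u=z_uA^*$ is the closed linear span of the functionals $a\mapsto\psi_g(bab')$ with $b,b'\in A$. In particular it is separable in norm.

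Set $\beta'_C=z_{u(C)}\beta_C$. This is an equivariant map with $0\leq\beta'_C\leq\beta_C$. To see that it is Borel, note that
$$\|\beta_C-\phi\|=\|\beta_C-\beta'_C\|+\|\beta'_C-\phi\|\qquad\text{for all }\phi\in N_{u(C)}.$$
So $\beta'_C$ is the norm limit of any sequence in $N_{u(C)}$ whose distance to $\beta_C$ tends to the infimum. Such a sequence can be chosen in a Borel way, since the functionals above provide a dense sequence in $N_{u(C)}$ depending on $C$ in a Borel way.

By ergodicity $\beta'_C(1)$ is almost everywhere equal to a constant $\theta$. As $\beta$ is extreme, we have $\beta'=\theta\beta$. Multiplying by $z_{u(C)}$ gives $\theta^2=\theta$. We treat the two possible values in turn. Let $h_k$ denote the half-apartment $\{\alpha_i<k\}$, and put $B_k(f)=\psi_{f|h_k}$.

\medskip
Assume that $\theta=0$. Choose $x$ with $\lfloor\alpha_i(x)\rfloor=-1$. The walls common to $Q(x,\omega_0)$ and $h_0$ are those of $Q(x,\sigma)$. By Lemma~\ref{lem:indep}, conditioning $f(\omega_0)$ on $f|_{h_0}$ is thus the same as conditioning it on $f|_{Q(x,\sigma)}$. Hence $B_0(f)\in N_{f(\sigma)}$ almost everywhere. On the other hand, $f(\omega_i)$ is determined by $f|_{h_0}$, and $\beta_{f(\omega_i)}(z_{f(\sigma)})=0$ almost everywhere.

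For almost every $g=f|_{h_0}$, Kaplansky's density theorem therefore yields elements $a_k\in A$ with $0\leq a_k\leq1$ such that $\beta_{g(\omega_i)}(a_k)\to1$ and $\psi_g(a_k)\to0$. Along a subsequence, $\beta_{f(\omega_0)}(a_k)\to0$ for $m_g$-almost every $f$. Evaluating on $2a_k-1$, we find $d_i=2$.

\medskip
Assume now that $\theta=1$. For almost every $g=f|_{h_0}$, the map $f\mapsto\beta_{f(\omega_0)}$ takes its values $m_g$-almost everywhere in the separable Banach space $N_{g(\sigma)}$. It is then Bochner integrable, and $(B_k)_{k\geq0}$ is its martingale along the $\sigma$-algebras $\B(h_k)$. Since the $h_k$ exhaust $\Sigma$, the $\Gamma$-invariant functions
$$e_k(f)=\|\beta_{f(\omega_0)}-B_k(f)\|$$
tend to $0$ almost everywhere. But $e_{2k}(f)=e_0(f\lambda^k)$, where $\lambda\in\Lambda$ is the coroot of $\alpha_i$. Thus $\overline m(e_0)=\overline m(e_{2k})\to0$, and $e_0=0$ almost everywhere.

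It follows that $\beta_{f(\omega_0)}$ is $\B(h_0)$-measurable. It is also measurable for the opposite half-apartment, which contains a sector pointing to $\omega_0$. Lemma~\ref{lem:reflection}, applied to $\beta_{f(\omega_0)}(a)$ for $a$ in a countable dense subset of $A$, gives $\beta_{f(\omega_0)}=\beta_{fs_i(\omega_0)}$ almost everywhere. Hence $d_i=0$.
\end{proof}

\subsection{Arbitrary pairs of chambers}

The next result is the heart of the paper. It does not require $\beta$ to be extreme.

\begin{proposition}\label{prop:separate}
There is a conull set $\Delta'\subset\Delta$ such that $\|\beta_C-\beta_{C'}\|\geq d_i$ for all $C,C'\in\Delta'$ with distinct vertices of type $i$.
\end{proposition}

\begin{proof}
It suffices to obtain the bound $d_i-\varepsilon$ for a given $\varepsilon>0$. Let $A_1$ be the set of self-adjoint elements of $A$ of norm at most $1$. Using a countable dense subset of $A_1$, choose a Borel map $a'\colon\F\to A_1$ such that
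$$(\beta_{f(\omega_0)}-\beta_{f(\omega_i)})(a'(f))>d_i-\varepsilon/2$$
almost everywhere. The map
$$a''(f)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}f)\,\gamma a'(\gamma^{-1}f)$$
takes values in $A_1$, satisfies the same inequality, and is $\Gamma$-equivariant. Its conditional expectations on $\B(Y)$ converge to it almost everywhere in norm as the finite convex set $Y$ increases to $\Sigma$. Taking $Y$ large, we obtain an equivariant map $a\colon\F\to A_1$, depending only on $f|_Y$, for which the numbers
$$b_0=\overline m\big(\beta_{f(\omega_0)}(a(f))\big)\qquad\text{and}\qquad b_i=\overline m\big(\beta_{f(\omega_i)}(a(f))\big)$$
satisfy $b_0-b_i>d_i-\varepsilon$.

Choose $t\in\Lambda$ with $\alpha_i(t)=0$ and $\alpha_j(t)<0$ for $j\neq i$. It is non-zero because $n\geq2$. Put
$$a_N(f)=\frac1N\sum_{k=1}^Na(ft^k)\in A_1.$$
Translations fix $\omega_0$ and $\omega_i$. By Proposition~\ref{prop:ergodic} and Birkhoff's theorem, for almost every $f$ we have
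\begin{equation}\label{eq:birkhoff}
\beta_{f(\omega_0)}(a_N(f))\to b_0\qquad\text{and}\qquad\beta_{f(\omega_i)}(a_N(f))\to b_i.
\end{equation}

Call an alcove $x$ of $\Sigma$ \emph{high} (resp.\ \emph{low}) if $\lfloor\alpha_i(x)\rfloor$ is at least (resp.\ at most) $\lfloor\alpha_i(y)\rfloor$ for all $y\in Y$. Every positive root other than $\alpha_i$ is negative on $t$. Hence, if $x$ is high, then $t^kY\subset Q(x,-\omega_0)$ for all large $k$. For any chamber $C$, the condition $\beta_C(a_N(f))\to b_0$ therefore depends only on $C$ and on the restriction of $f$ to $Q(x,-\omega_0)$. Given $f(x)=c$, this restriction is independent of $f(\omega_0)$ by Lemma~\ref{lem:indep}. Combining \eqref{eq:birkhoff}, Fubini's theorem and Lemma~\ref{lem:null}, we see that almost every $C\in\Delta$ has the following property.
\begin{itemize}
\item[(a)] If $f_0(\omega_0)=C$ and $x$ is high, then $\beta_C(a_N(f))\to b_0$ for almost every $f$ with $f(x)=f_0(x)$.
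\end{itemize}
Likewise, if $x'$ is low then $t^kY\subset Q(x',-\omega_i)$ for all large $k$, and almost every $C'\in\Delta$ has the following property.
\begin{itemize}
\item[(b)] If $f_1(\omega_i)=C'$ and $x'$ is low, then $\beta_{C'}(a_N(f))\to b_i$ for almost every $f$ with $f(x')=f_1(x')$.
\end{itemize}
Let $\Delta'$ be a conull set of chambers having both properties.

Let $C,C'\in\Delta'$ have distinct vertices of type $i$. By Lemma~\ref{lem:pairs}(ii), there are $f_0,f_1\in\F$ with $f_0(\omega_0)=C$ and $f_1(\omega_i)=C'$ which agree on a high alcove $x$ and on a low alcove $x'$. The set of those $f$ which agree with $f_0$ at $x$ and at $x'$ is open and non-empty, so it has positive measure. It therefore contains some $f$ for which the conclusions of (a) and (b) both hold. Then
$$\|\beta_C-\beta_{C'}\|\geq\lim_N(\beta_C-\beta_{C'})(a_N(f))=b_0-b_i>d_i-\varepsilon.\qedhere$$
\end{proof}

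\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Let $J=\{i : d_i=2\}$. By Proposition~\ref{prop:separate}, on a conull set we have $\|\beta_C-\beta_{C'}\|=2$ whenever $C$ and $C'$ have distinct faces of type $J$. By Proposition~\ref{prop:adjacent}, we have $d_j=0$ for $j\notin J$. So the map $f\mapsto\beta_{f(\omega_0)}$ is almost everywhere invariant under $\langle s_j : j\notin J\rangle$, and Lemma~\ref{lem:factor} gives the other case.
\end{proof}

\begin{remark}
Let $q\colon\Delta\to Z$ be a measurable equivariant map to a compact metrisable $\Gamma$-space. Sending $C$ to the Dirac measure at $q(C)$ defines an extreme boundary map for $A=C(Z)$. Hence, on a conull set, the fibres of $q$ are those of the projection onto the simplices of some type $J$. This is the factor theorem mentioned in the introduction.
\end{remark}

\section{Characters and Chabauty limits}\label{sec:char}

\subsection{Invariant convex sets of states}

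A unitary representation $\pi$ on a Hilbert space $\mathcal H$ is \textbf{amenable} if the algebra of bounded operators on $\mathcal H$ has a state invariant under conjugation by the image of $\pi$. This holds if and only if $\pi\otimes\overline\pi$ weakly contains the trivial representation \cite{Bek90}. For a group with Kazhdan's property (T), an amenable representation thus has a non-zero finite-dimensional subrepresentation. We shall use Oppenheim's theorem \cite{Opp} that every uniform lattice of $X$ has property (T).

Let $C^*_\pi(\Gamma)$ be the $C^*$-algebra generated by $\pi(\Gamma)$. We view its states as positive definite functions on $\Gamma$.

\begin{theorem}\label{thm:states}
Let $\Gamma<\Aut(X)$ and let $\pi$ be a unitary representation of $\Gamma$. Assume one of the following:
\begin{enumerate}[(1)]
\item $\Gamma$ is a type-preserving lattice and $\pi$ is not amenable;
\item $\Gamma$ is a uniform lattice and $\pi$ has no non-zero finite-dimensional subrepresentation.
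\end{enumerate}
Then every non-empty compact convex conjugation-invariant set $\K$ of states of $C^*_\pi(\Gamma)$ contains $\one_e$.
\end{theorem}

\begin{proof}
Let $\Gamma_0$ be the type-preserving subgroup of $\Gamma$, which is normal and of finite index. In both cases $\pi|_{\Gamma_0}$ is not amenable. By compactness of the state space of the algebra of bounded operators, some separable $C^*$-subalgebra $A\supset\pi(\Gamma)$ has no state invariant under conjugation by $\Gamma_0$. We apply Section~\ref{sec:boundary} to this action of $\Gamma_0$ on $A$.

Let $\beta$ be an extreme boundary map. The set $J$ of Theorem~\ref{thm:boundary} is non-empty, since otherwise $\beta$ would be constant and would give an invariant state. Let $\gamma\in\Gamma_0\setminus\{e\}$. By Proposition~\ref{prop:free}, we have $\|\beta_C-\gamma\beta_C\|=2$ for almost every $C$. In the GNS representation of $\beta_C$, with cyclic vector $\xi$, these two states are given by the unit vectors $\xi$ and $\pi(\gamma)\xi$. Therefore
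$$2=\|\beta_C-\gamma\beta_C\|\leq2\big(1-|\langle\pi(\gamma)\xi,\xi\rangle|^2\big)^{1/2},$$
that is, $\beta_C(\pi(\gamma))=0$. This conclusion defines a closed convex condition on $\beta$. By the Krein--Milman theorem it holds for every boundary map.

The states of $A$ whose restriction to $C^*_\pi(\Gamma)$ lies in $\K$ form a non-empty compact convex invariant set. By Lemma~\ref{lem:exist} this set is the target of a boundary map. Hence some $\varphi\in\K$ vanishes on $\Gamma_0\setminus\{e\}$.

If $\Gamma=\Gamma_0$ we are done. Otherwise $\Gamma$ is uniform. In the GNS representation of $\varphi$, the translates of the cyclic vector by the elements of any one coset of $\Gamma_0$ are orthonormal, so $\varphi\in\ell^2(\Gamma)$ by Bessel's inequality. An element of $\Gamma$ with a finite conjugacy class has a cocompact centraliser, and thus bounded displacement. It fixes $\bd X$ pointwise, and so is trivial. By B.~H.~Neumann's lemma, any finite subset of $\Gamma\setminus\{e\}$ can therefore be conjugated outside any given finite set. It follows that $\one_e$ is a pointwise limit of conjugates of $\varphi$.
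\end{proof}

\subsection{Characters and stabilisers}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
(i) Let $\varphi$ be an extreme character, with GNS representation $\pi$. Then $\pi(\Gamma)''$ is a factor, and $\varphi$ is given by a normal trace on it. If $\pi$ has a non-zero finite-dimensional subrepresentation, this factor is a matrix algebra, and $\varphi$ is the normalised trace of a finite-dimensional irreducible representation. Otherwise, Theorem~\ref{thm:states} with $\K=\{\varphi\}$ gives $\varphi=\one_e$.

\medskip\noindent
(ii) If $\pi$ has no non-zero finite-dimensional subrepresentation, take for $\K$ the set of all states of $C^*_\pi(\Gamma)$. We find that $\one_e$ is such a state, which means that $\pi$ weakly contains the regular representation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chab}]
(i) Let $L<\Gamma$ have infinite index, and let $\pi$ be the representation on $\ell^2(\Gamma/L)$. All orbits in $\Gamma/L\times\Gamma/L$ are infinite, so $\pi\otimes\overline\pi$ has no non-zero invariant vector. Hence $\pi$ has no non-zero finite-dimensional subrepresentation. The indicator functions of the conjugates of $L$ are states of $C^*_\pi(\Gamma)$. By Theorem~\ref{thm:states}, their closed convex hull contains $\one_e$.

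Let $E\subset\Gamma\setminus\{e\}$ be finite. If every conjugate of $L$ met $E$, the inequality $\sum_{\gamma\in E}\varphi(\gamma)\geq1$ would hold for all $\varphi$ in this convex hull, whereas it fails for $\one_e$. So some conjugate of $L$ misses $E$, as required.

\medskip\noindent
(ii) Suppose that some $\gamma\neq e$ fixes a non-empty open set pointwise. By minimality, finitely many translates of this set cover the space. Thus every point stabiliser meets a fixed finite set of conjugates of $\gamma$. By (i) the stabilisers have finite index. So there is a finite orbit, and by minimality the space is finite.

\medskip\noindent
(iii) Let $\Gamma$ act ergodically on a non-atomic standard probability space $(Z,\mu)$, preserving $\mu$. Almost all orbits are infinite. As in (i), the representation
$$\pi=\int_Z^\oplus\ell^2(\Gamma/\Gamma_z)\,d\mu(z)$$
has no non-zero finite-dimensional subrepresentation. The function $\varphi(\gamma)=\mu\{z : \gamma z=z\}$ is a conjugation-invariant state of $C^*_\pi(\Gamma)$. Theorem~\ref{thm:states} gives $\varphi=\one_e$, so the action is essentially free.
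\end{proof}

\end{document}
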